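\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\iu}{\mathrm{i}}
\newcommand{\ep}[1]{\mathrm{e}^{#1}}
\newcommand{\hilb}{\mathcal{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\teop}{\hfill$\square$}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}

\title{Lee-Yang zeros and the statistics of charge transport for interacting electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By means of a Lee-Yang theorem for fermionic Gaussian integrals we determine the long time counting statistics of a weakly interacting sample between tight-binding leads. The admissible interaction does not depend on time, bias or temperature, and the temperature may be zero. The cumulant generating function per unit time has a limit, given by a convergent series whose first term is the Levitov-Lesovik formula. At zero temperature we identify the logarithmic correction to this limit, which proves for weak interactions a conjecture of Carr, Schmitteckert and Saleur. For partially transmitting two-terminal conductors at zero temperature we also prove a large deviation principle over the whole range of currents.
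\end{abstract}

\section{Introduction}

A conductor is noisy even at zero temperature. The leads supply electrons at a regular rate, but each electron is transmitted or reflected at random. For independent electrons this picture becomes exact over long times, as found by Levitov and Lesovik \cite{LL}. The meaning of their determinant formula for infinite Fermi seas was established by Avron, Bachmann, Graf and Klich \cite{ABGK}.

Electrons in a small sample are not independent. They scatter inelastically and in pairs, and much of the interest in counting statistics comes from its ability to reveal such processes. The usual theory expands in the interaction and takes the long time limit term by term. It presumes that the limit exists, and that the expansion stays meaningful as time grows and temperature falls. The obstacle to a proof is the memory of the Fermi sea. Its correlations decay like $1/t$, which is not integrable. Already for independent electrons this memory leaves a term of order $\log t$ in the cumulants.

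We shall justify both presumptions and compute the logarithmic term. The main observation is that a fermionic perturbation series converges as soon as the propagator is bounded as an operator. No decay is needed. The reason is the one behind the Lee-Yang circle theorem.

Section~\ref{LLs} expresses the interacting generating function through the Levitov-Lesovik operator, explains the idea and discusses earlier work. The results are stated in Section~\ref{Results} and proved in Section~\ref{Proofs}. Section~\ref{exa} checks the hypotheses for two standard models.

\section{The Levitov-Lesovik formula and its interacting counterpart}\label{LLs}

Let the one-particle space $\hilb$ be finite dimensional for the moment. We write $\Gamma$, $\dd\Gamma$ for second quantization, $\Tr$ for the trace on Fock space and $\tr$ for one-particle traces. The Hamiltonian is
\[
H=\dd\Gamma(h)+uW\,,
\]
where $W$ conserves the number of particles. The initial density matrix $P$ is quasi-free and gauge-invariant, with one-particle density $N$, and $N'=1-N$. A projection $Q$ commuting with $N$ selects the region in which charge is counted. Let $p_t(n)$ be the probability that measurements of $\dd\Gamma(Q)$ at times $0$ and $t$ show an increase by $n$. Then $\chi_t(\lambda)=\sum_np_t(n)\ep{\lambda n}$ is the case $\xi=\lambda Q$ of
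\begin{equation}\label{chi}
\chi_t[\xi]=\Tr\bigl(P\,\ep{\iu tH}\,\Gamma(\ep{\xi})\,\ep{-\iu tH}\,\Gamma(\ep{-\xi})\bigr)\,,\qquad([\xi,N]=0)\,.
\end{equation}
Adding a constant to $\xi$ has no effect.

Write $\ep{-\iu tH}=\Gamma(\ep{-\iu th})U_t$. Then $\iu\partial_tU_t=uW(t)U_t$, where $W(t)$ arises from $W$ by the substitution $a^\#(\phi)\mapsto a^\#(\ep{\iu th}\phi)$. We set
\begin{equation}\label{BDM}
B=\ep{\iu th}\ep{\xi}\ep{-\iu th}\,,\qquad D=N'\ep{\xi}+BN\,,\qquad M=ND^{-1}\,,
\end{equation}
assuming that $D$ is invertible. Eq.~(\ref{chi}) becomes
\begin{equation}\label{factor}
\chi_t[\xi]=\det(D\ep{-\xi})\,\langle U_t^{-1}|U_t\rangle\,,\qquad
\langle X|Y\rangle=\frac{\Tr(P\,\Gamma(\ep{-\xi})X\Gamma(B)Y)}{\Tr(P\,\Gamma(\ep{-\xi})\Gamma(B))}\,.
\end{equation}
The first factor is the Levitov-Lesovik determinant. The second is evaluated by Wick's rule. Indeed, for $0<N<1$ the operator $P\,\Gamma(\ep{-\xi})$ is a multiple of $\Gamma(A)$ with $A=\ep{-\xi}N/N'$, and $M=(A^{-1}+B)^{-1}$; general $N$ follow by continuity. Using $\Gamma(B)a^*(\phi)=a^*(B\phi)\Gamma(B)$ one finds the contractions
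\begin{equation}\label{contr}
\begin{gathered}
\begin{pmatrix}\langle1|a^*(\phi')a(\phi)\rangle&\langle a^*(\phi')|a(\phi)\rangle\\
-\langle a(\phi)|a^*(\phi')\rangle&\langle a^*(\phi')a(\phi)|1\rangle\end{pmatrix}
=\bigl((\phi,\mathcal M_{\nu\nu'}\phi')\bigr)_{\nu,\nu'=+,-}\,,\\
\mathcal M=\begin{pmatrix}MB&M\\BMB-B&BM\end{pmatrix}.
\end{gathered}
\end{equation}
For infinite leads with scattering matrix $S(E)$ the determinant grows at the rate
\begin{equation}\label{f0}
f_0(\lambda)=\int\frac{\dd E}{2\pi}\log\det\bigl(N'(E)+S(E)^*\ep{\lambda Q}S(E)N(E)\ep{-\lambda Q}\bigr)\,.
\end{equation}

The difficulty lies in the second factor of (\ref{factor}). It is entire in $u$, but its logarithm is needed, so its zeros must be kept away from $u=0$ for all $t$. The standard estimates \cite{Sal} involve the time integral of the modulus of the contractions, which diverges at zero temperature. Their Fourier transforms, on the other hand, merely jump at the Fermi energies and stay bounded.

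A caricature shows why this suffices. With discrete times and a density-density interaction between two species, the factor has the form
\[
\sum_{X\subset\{1,\dots,t\}}u^{|X|}\det C_X\,\det C'_X\,,
\]
where $C_X$, $C'_X$ are principal submatrices of the two propagators. If $\|C\|,\|C'\|<1$, then $\sum_Xz^X\det C_X=\det(1+C\operatorname{diag}z)$ has no zeros in the closed unit polydisc, and neither has its primed version. By Asano contraction this property passes to the coefficientwise product. Hence there are no zeros with $|u|\le1$, whatever the value of $t$.

We briefly place this in context. For independent electrons, the limit (\ref{f0}) is treated rigorously in \cite{JOPP}, the zeros of $\chi_t$ lie at negative $\ep\lambda$ \cite{AI}, and the logarithmic corrections were computed in \cite{MA,Has}. For weak local interactions, steady states, linear response and a central limit theorem for observables are known \cite{FMU,JOP,JPP,CMP}. These works rest on an expansion in nested commutators \cite{BM}, which is lost once a counting field makes the forward and backward evolutions differ. Limiting generating functions were constructed in \cite{dR,BBJPP} for systems weakly coupled to their reservoirs, on bounded sets of counting fields. There the correlations must decay exponentially, which excludes a sharp Fermi edge as well as band edges. In \cite{AGMT} the existence of the limit is a hypothesis. In the physics literature, the perturbation theory of the Anderson model was developed in \cite{GK}. Carr, Schmitteckert and Saleur \cite{CSS} conjectured, with numerical support, that for an interacting single channel at zero temperature the leading finite time correction is logarithmic, with a coefficient universally fixed by the voltage derivative of the long time limit.

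As for methods, the contraction argument is due to Asano and Ruelle \cite{As,Ru}; see \cite{Hi} for coefficientwise products. Our treatment of graphs follows Mingo and Speicher \cite{MS}. The logarithmic term is obtained by making precise two ideas of Fermi liquid theory: the self-energy is regular at the Fermi energy \cite{Lut}, and infrared exponents are squares of phase shifts \cite{ND}.

Our aim is to control (\ref{factor}) for all times, with an interaction strength that remains fixed down to zero temperature.

\section{Results}\label{Results}

The sites $y$ of the model form a finite set, the sample, and $m$ copies of $\{1,2,\dots\}$, the leads. Spin, if present, is part of the label of a site. We let $|y|$ be the position of $y$ along its lead, and $|y|=0$ in the sample. The space $\hilb$ has the orthonormal basis $(\delta_y)$. The operator $h_0$ vanishes on the sample and has matrix elements $1/2$ between neighbors in a lead, so that each lead has the band $[-1,1]$. We take $h=h_0+v$, where $v$ is a selfadjoint matrix with finitely many non-zero entries. The interaction $W$ is any selfadjoint, number conserving polynomial in finitely many $a^\#(\delta_y)$. The projection $Q$ is onto a union of leads.

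The density $N$ is block diagonal. On the sample it is any matrix between $0$ and $1$. On lead $j$ it is $N_j(h_0)$, where
\[
N_j(E)=\bigl(1+\ep{\beta_j(E-\mu_j)}\bigr)^{-1}\,,\qquad 0<\beta_j\le\infty\,,\quad\mu_j\in\mathbb R\,.
\]
For $\xi=\lambda Q+\alpha h_0+\alpha'$ we define $\chi_t[\xi]$ as the limit of (\ref{chi}) when the length of the leads tends to infinity. The limit exists and is entire in $\lambda,\alpha,u$. This is seen from the Dyson series, since $\Gamma(\ep\xi)H\Gamma(\ep{-\xi})-\dd\Gamma(h)$ is a polynomial in the fields with norm bounded uniformly in that length. For real $u$ the limit $\chi_t(\lambda)$ therefore generates a probability distribution $p_t$ on $\mathbb Z$.

\begin{thm}\label{thm}
Assume that, for all sites $y,y'$,
\begin{equation}\label{A}
G_{yy'}(z)=(\delta_y,(h-z)^{-1}\delta_{y'})\quad\text{is bounded on }\mathbb C\setminus\mathbb R\,.
\end{equation}
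Let $\mathcal D=\{\lambda:|\Re\lambda|<a,\ |\Im\lambda|<b\}$ with $a<\infty$ and $b<\pi$. There is a $u_0>0$, independent of $t$ and $N$, such that (i-iii) hold for $\lambda\in\mathcal D$ and complex $|u|<u_0$.

\noindent{\rm(Any temperature)}
\begin{enumerate}
\item[(i)] $\chi_t(\lambda)\neq0$ for all $t\ge0$.
\item[(ii)] There is a function $f$, analytic in $(\lambda,u)$, such that for $t\ge2$
\begin{equation}\label{main}
\log\chi_t(\lambda)=tf(\lambda)+O(\log t)\,,\qquad f(\lambda)=f_0(\lambda)+O(u)\,,
\end{equation}
uniformly in $\lambda$, $u$ and $N$. It depends on $N$ only through the functions $N_j\in L^1([-1,1])$, and is Lipschitz continuous in them.
\end{enumerate}

\noindent{\rm(Zero temperature)} Suppose $\beta_j=\infty$ and $|\mu_j|<1$ for all $j$.
\begin{enumerate}
\item[(iii)] There is an analytic function $\gamma$ such that, locally uniformly,
\begin{equation}\label{log}
\log\chi_t(\lambda)=tf(\lambda)+\gamma(\lambda)\log t+o(\log t)\,,\qquad(t\to\infty)\,.
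\end{equation}
If the $\mu_j$ are distinct, then
\begin{equation}\label{css}
\gamma(\lambda)=\sum_{j=1}^m\Bigl(\frac{\partial f(\lambda)}{\partial\mu_j}\Bigr)^2\,.
\end{equation}
If the sites fall into species whose particle numbers are conserved by $h$ and $W$, it is enough that the $\mu_j$ be distinct within each species.
\item[(iv)] Let $Q$ project onto $m/2$ leads of Fermi energy $\mu_R$, and let the others have Fermi energy $\mu_L=\mu_R+V>\mu_R$. Suppose that the transmission probabilities $\tau_i(E)$, i.e.\ the eigenvalues of $(1-Q)S(E)^*QS(E)(1-Q)$ on the range of $1-Q$, lie in $(0,1)$ for $E\in[\mu_R,\mu_L]$. Then there is a $u_1>0$ such that, for real $|u|<u_1$, the limit
\[
f(\lambda)=\lim_{t\to\infty}t^{-1}\log\chi_t(\lambda)
\]
exists and is real analytic on {\em all} of $\mathbb R$, and $\sup_{\lambda\in\mathbb R}|f(\lambda)-f_0(\lambda)|=O(u)$.
\end{enumerate}
\end{thm}

\noindent{\bf Remarks.}
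1) The logarithms are the branches vanishing at $\lambda=0$. The restriction $b<\pi$ is necessary, because for $u=0$ the zeros of $\chi_t$ lie on $\Im\lambda=\pi$ modulo $2\pi$ \cite{AI}.

2) Hypothesis (\ref{A}) concerns the non-interacting sample. It excludes bound states and resonances at the band edges. The coupling to the leads need not be small.

3) By (ii), the series of $f$ in powers of $u$ converges, its coefficients are the long time limits of those of $t^{-1}\log\chi_t$, and the limits $t\to\infty$ and $\beta_j\to\infty$ commute. By (iii), the error term in (\ref{main}) is sharp.

4) No parameter of the sample appears explicitly in (\ref{css}). For two leads it is the conjecture of \cite{CSS}, in a form that needs no symmetry between them; see Example~2.

5) In (i-iii) the bound $u_0$ depends on $\mathcal D$. In (iv) one bound $u_1$, which may depend on $\mu_L,\mu_R$, serves all real $\lambda$.

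6) The theorem is limited to weak interactions. It makes no claim about the Kondo regime, nor about the strongly coupled model simulated in \cite{CSS}.

\begin{cor}\label{cor}
Let $u$ be real and $|u|<u_0$. The $k$-th cumulant of $p_t$ is $tf^{(k)}(0)+O(\log t)$. In case (iii) it is $tf^{(k)}(0)+\gamma^{(k)}(0)\log t+o(\log t)$. The law of $(n-tf'(0))/\sqrt t$ tends to the centered Gaussian of variance $f''(0)$.

In case (iv), $n/t$ satisfies a large deviation principle with speed $t$ and rate function $I(\jmath)=\sup_{\lambda\in\mathbb R}(\lambda\jmath-f(\lambda))$. This function is finite precisely on $[0,mV/4\pi]$, where it differs from the non-interacting one by $O(u)$ uniformly.
\end{cor}

\section{Proofs}\label{Proofs}

The corollary is dealt with first. Two sets of preliminaries follow: the Lee-Yang theorem, which does not refer to the model, and some one-particle estimates. Together they give parts (i, ii). For part (iii) we show that, near the Fermi energies, the interaction can be replaced by its self-energy. Part (iv) uses energy conservation to keep the propagator bounded as $\lambda\to\pm\infty$. Throughout, $\|\cdot\|_1$ is the trace norm.

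\subsection{Proof of Corollary \ref{cor}}

The claims about cumulants follow from Cauchy's formula. The error term in (\ref{main}) vanishes at $\lambda=0$, so it is $O(|\lambda|\log t)$ by the Schwarz lemma. Taking $\lambda=\iu\theta/\sqrt t$ gives the Gaussian limit. In case (iv), $f$ is finite and differentiable on $\mathbb R$, and the G\"artner-Ellis theorem (\cite{DZ}, Thm.~2.3.6) gives the large deviation principle. Moreover,
\[
f_0(\lambda)=\int_{\mu_R}^{\mu_L}\frac{\dd E}{2\pi}\sum_{i=1}^{m/2}\log\bigl(1-\tau_i(E)+\tau_i(E)\ep\lambda\bigr)
\]
differs from $(mV/4\pi)\max(\lambda,0)$ by a bounded function. The remaining claims follow, because the Legendre transform does not increase uniform distances.\teop

\subsection{Preliminaries: a Lee-Yang theorem}

Let $x$ run over a set of $\ell<\infty$ times, and $k$ over a countable ordered set of labels. Let $\bar\psi_{xk},\psi_{xk}$ be Grassmann variables. A bounded operator $C$ on the $\ell^2$-space of pairs $(x,k)$ defines the Gaussian expectation
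\[
\Bigl\langle\prod_{p=1}^q\bar\psi_{a_p}\psi_{b_p}\Bigr\rangle_C=\det(C_{b_pa_{p'}})_{p,p'=1}^q\,,
\]
whose modulus is at most $\|C\|^q$. A {\em weight} at time $x$ is a series
\[
w_x=\sum_{I,J}w_x(I,J)\prod_{p=1}^q\bar\psi_{xi_p}\psi_{xj_p}\,,
\]
where $I=\{i_1<\dots<i_q\}$ and $J=\{j_1<\dots<j_q\}$ are sets of labels, $q\ge0$. Fix numbers $r_k>0$ with $\sum r_k^2\le1$ and put
\[
\|w_x\|_R=\sum_{I,J}|w_x(I,J)|\prod_{p=1}^q\frac{R}{r_{i_p}r_{j_p}}\,.
\]
This norm is submultiplicative. Our weights will have finite norm for every $R$, so that
\[
Z(C)=\Bigl\langle\prod_xw_x\Bigr\rangle_C
\]
converges absolutely and is entire in $C$.

\begin{prop}\label{LY}
Suppose $\|w_x-1\|_R\le\epsilon\le1/8$ for all $x$.
\begin{enumerate}
\item[(a)] If $\|C\|<R$, then $Z(C)\ne0$. Let $F=\log Z$, by continuation from $w_x=1$. Replacing one weight by $1$ changes $F$ by at most $2\epsilon$. In particular $|F|\le2\epsilon\ell$.
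\item[(b)] If $\|C\|\le R/2$, the derivative of $F$ in a trace class direction $K$ is $\tr(F'(C)K)$, with $\|F'(C)\|\le2\epsilon/R$.
\item[(c)] If $\|C\|\le R/2$, then $|Z(C+K)|\le|Z(C)|\exp(2\|K\|_1/R)$ for every trace class $K$.
\end{enumerate}
\end{prop}

\paragraph{Proof.} (a) We first show $Z\neq0$ under the weaker condition $\|w_x-1\|_R<1$, for finitely many labels. Introduce complex variables $z_{xij}$, $z'_{xij}$, and let $z$ be the block diagonal matrix with entries $z_{xij}\,r_ir_j/R$. The polynomials
\begin{align*}
P_1&=\Bigl\langle\prod_{x,i,j}\Bigl(1+z_{xij}\frac{r_ir_j}{R}\,\bar\psi_{xi}\psi_{xj}\Bigr)\Bigr\rangle_C=\det(1+Cz)\,,\\
P_2&=\prod_x\sum_{I,J}w_x(I,J)\prod_{p=1}^q\frac{R}{r_{i_p}r_{j_p}}\,z'_{xi_pj_p}
\end{align*}
are affine in each variable. Neither vanishes on the closed unit polydisc. For $P_1$ this is because each block of $z$ has Hilbert-Schmidt norm at most $1/R$. For $P_2$ it is because each factor is at distance less than $1$ from $1$.

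Suppose that $c_0+c_1\zeta+c_2\zeta'+c_3\zeta\zeta'\ne0$ for $|\zeta|,|\zeta'|\le1$. Setting $\zeta=\zeta'$ and considering the product of the roots gives $|c_3|<|c_0|$, whence $c_0+c_3\ne0$. We apply this to $P_1P_2$ and to one pair $(z_{xij},z'_{xij})$ after the other, with the remaining variables anywhere in the unit disc. In the end we are left with the sum of the products of corresponding coefficients of $P_1$ and $P_2$. That sum is $Z(C)$, which is therefore not zero.

Now replace $w_x$ by $1+\zeta_x(w_x-1)$. We have shown that $Z\ne0$ on the polydisc $|\zeta_x|<1/\epsilon$. Since $Z=1$ at its center, Hurwitz's theorem extends this to infinitely many labels. As a function of a single $\zeta_x$, $Z$ is thus proportional to $1+c\zeta_x$ with $|c|\le\epsilon$, and $|\log(1+c)|\le2\epsilon$.

(b) Let $K$ have rank one and norm one. Every minor of $C+\zeta K$ is affine in $\zeta$, and hence so is $Z(C+\zeta K)$. It has no zero with $|\zeta|<R/2$, so its logarithmic derivative at $0$ is at most $2/R$ in modulus. Thus $\|F'(C)\|\le2/R$. This bound holds on the whole polydisc $|\zeta_x|<1/\epsilon$, and $F'=0$ at the center. The Schwarz lemma supplies the factor $\epsilon$.

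(c) By continuity we may take $K$ of finite rank, with singular value decomposition $\sum s_iK_i$. The polynomial $Z(C+\sum\zeta_iK_i)/Z(C)$ is affine in each variable and has no zeros for $|\zeta_i|<R/2$. Set the variables in a subset $X$ equal to each other, and the others to zero. The product of the roots shows that the coefficient of $\prod_{i\in X}\zeta_i$ is at most $(2/R)^{|X|}$ in modulus. The value at $\zeta_i=s_i$ is hence bounded by $\prod(1+2s_i/R)$.\teop

\subsection{Preliminaries: one-particle estimates}

We identify the lead subspace of $\hilb$ with $L^2([-1,1],\mathbb C^m)$, on which $h_0$ is multiplication by $E=\cos\kappa$. A lead site has the wave function $\hat\delta_y=(\frac\pi2\sin\kappa)^{-1/2}\sin(|y|\kappa)$ in its own component. For sample sites we put $\hat\delta_y=0$.

By (\ref{A}), $h$ has purely absolutely continuous spectrum. As $v$ has finite rank, the wave operators $\Omega_\pm=\lim_{s\to\pm\infty}\ep{\iu sh}\ep{-\iu sh_0}$ map the lead subspace unitarily onto $\hilb$. The functions $\phi_y=\Omega_-^*\delta_y$ and $S=\Omega_+^*\Omega_-$ are given by the stationary formulas \cite{Ya}
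\begin{align*}
\phi_y(E)&=\hat\delta_y(E)-\sum_{y',y''}\hat\delta_{y'}(E)\,v_{y'y''}G_{y''y}(E-\iu0)\,,\\
S(E)&=1-2\pi\iu\sum_{y,y'}\bigl(v-vG(E+\iu0)v\bigr)_{yy'}\,|\hat\delta_y(E)\rangle\langle\hat\delta_{y'}(E)|\,.
\end{align*}
Put $z=(\zeta+\zeta^{-1})/2$ with $|\zeta|<1$. The resolvent of a lead has entries polynomial in $\zeta$, so each $G_{y'y}$ is rational in $\zeta$. By (\ref{A}) it has no poles on the unit circle. Once $y$ lies beyond $y'$ and the support of $v$, moving it outwards by one site multiplies $G_{y'y}$ by $\zeta$. It follows that $S$ is smooth in $\kappa$. It also follows that $\phi_y$, extended by zero to $\mathbb R$, is absolutely continuous and H\"older continuous, with total variation and H\"older norm polynomially bounded in $|y|$. We write $\Var$ for the total variation on $\mathbb R$.

\begin{lma}\label{hankel}
Let $g$ be supported in $[-\pi,\pi]$, $\hat g(s)=\int\ep{\iu sE}g(E)\dd E$, and $x_0\ge0$. Consider the operator from $\mathbb C^\ell$ to $L^2(\mathbb R_+)$, or to $\ell^2(\mathbb N)$, with kernel $\hat g(r+x_0+x)$, $(x=0,\dots,\ell-1)$. Its trace norm is $O(\Var(g)\log(1+\ell))$. It is $o(\log\ell)$ if $g$ is absolutely continuous on $\mathbb R$.
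\end{lma}

\paragraph{Proof.} A single column has norm $O(\|g\|_\infty)$, so we may take $x\ge1$. Since $\hat g(s)=\iu s^{-1}\int\ep{\iu sE}\dd g(E)$, the operator is an integral, with respect to $\dd g$, of products of unitaries with the kernel $(r+x_0+x)^{-1}=\int_0^\infty\ep{-p(r+x_0+x)}\dd p$. This integral of rank one operators has trace norm at most
\[
\int_0^\infty(2p)^{-1/2}\min\bigl(\ell,(\ep{2p}-1)^{-1}\bigr)^{1/2}\,\dd p=O(\log(1+\ell))\,.
\]
If $g$ is smooth, the norms of the columns are summable. An absolutely continuous $g$ is a limit of smooth ones in variation.\teop\newline

Let $\ell=\lceil t\rceil$, and let $(e_x)$ be the standard basis. For bounded $\phi$ in the lead subspace define $J_\phi e_x=\ep{\iu xE}\phi$, $(x=0,\dots,\ell-1)$. Then $\|J_\phi\|\le\sqrt{2\pi}\|\phi\|_\infty$ and $\Omega_-J_{\phi_y}e_x=\ep{\iu xh}\delta_y$. In the weak sense,
\[
(\Omega_--1)J_\phi e_x=-\iu\sum_{y,y'}v_{yy'}\int_0^\infty\ep{-\iu rh}\delta_y\,\bigl(\hat\delta_{y'},\ep{\iu(r+x)E}\phi\bigr)\,\dd r\,.
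\]
The map $\varphi\mapsto\int\varphi(r)\ep{-\iu rh}\delta_y\,\dd r$ is bounded on $L^2(\mathbb R_+)$, since $\phi_y$ is bounded. By Lemma~\ref{hankel},
\begin{equation}\label{wave}
\|(\Omega_--1)J_\phi\|_1=O(\Var(\phi)\log t)\,,\qquad\|(\Omega_--1)J_{\phi_y}\|_1=o(\log t)\,.
\end{equation}
The first estimate also holds for $(\Omega_+-1)\ep{-\iu th_0}J_\phi$, with $t-x$ in the role of $x$.

We define $m\times m$ matrices $D(E)$, $M(E)$, $\mathcal M_{\nu\nu'}(E)$ by (\ref{BDM}, \ref{contr}), starting from $N(E)$, $\xi(E)$ and $B(E)=S(E)^*\ep{\xi(E)}S(E)$.

\begin{lma}\label{one}
Let $\xi=\lambda Q+\alpha h_0+\alpha'$ vary in a compact set on which $\|\Im\xi\|<\pi/2$. Then $D$ and $D(E)$ have inverses bounded uniformly in $\xi,t,N,E$. With the same uniformity, for $t\ge2$ and each entry $X$ of $\mathcal M$,
\begin{gather}
\|X\Omega_-J_\phi-\Omega_-J_{X(\cdot)\phi}\|_1=O(\Var(\phi)\log t)\,,\label{symb}\\
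\log\det(D\ep{-\xi})=t\int_{-1}^1\frac{\dd E}{2\pi}\log\det\bigl(D(E)\ep{-\xi(E)}\bigr)+O(\log t)\,.\label{free}
\end{gather}
\end{lma}

\paragraph{Proof.} There is an $\eta>0$ with $\Re\ep\xi\ge\eta$, and hence $\Re B\ge\eta$. Since the normal operator $\xi$ commutes with $N$,
\[
\Re(N\varphi,D\varphi)=\Re(\varphi,NN'\ep\xi\varphi)+\Re(N\varphi,BN\varphi)\ge\eta\|N\varphi\|^2\,.
\]
So $\|N\varphi\|\le\|D\varphi\|/\eta$. Together with $N'\varphi=\ep{-\xi}(D\varphi-BN\varphi)$ this bounds $D$ from below. The operator $D-\ep\xi=(B-\ep\xi)N$ is trace class, because
\begin{equation}\label{Btr}
B-\ep\xi=\int_0^t\ep{\iu rh}\,\iu[v,\ep\xi]\,\ep{-\iu rh}\,\dd r\,.
\end{equation}
Thus $D$ has index zero and is invertible. The same bound applies to $D(E)$, and to finite leads.

For $X=N$ and $X=\ep\xi$, the operator in (\ref{symb}) is $X(\Omega_--1)J_\phi-(\Omega_--1)J_{X(\cdot)\phi}$, and (\ref{wave}) applies. For $X=B$ it is
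\[
\ep{\iu th}\bigl(\ep\xi(\Omega_+-1)-(\Omega_+-1)\ep\xi\bigr)\ep{-\iu th_0}J_{S\phi}\,,
\]
which is estimated likewise. Among uniformly bounded operators $X$ with $X(\cdot)$ of uniformly bounded variation, property (\ref{symb}) passes to sums and products. It passes to uniformly bounded inverses too, by applying it to $X(\cdot)^{-1}\phi$. This proves (\ref{symb}).

For (\ref{free}) replace $\xi$ by $s\xi$ in (\ref{BDM}), $0\le s\le1$. The derivative of the left side with respect to $s$ is
\[
\tr\bigl((\ep{\iu th}\xi\ep{-\iu th}-\xi)MB\bigr)=\sum_{y,y'}\Xi_{yy'}\int_0^t(\ep{\iu rh}\delta_{y'},MB\,\ep{\iu rh}\delta_y)\,\dd r\,,
\]
where $\Xi=\iu[v,\xi]$ has finitely many entries. Write $r=x+r'$ with $0\le r'<1$, and use (\ref{symb}) with $\phi=\ep{\iu r'E}\phi_y$. The integral becomes $t\int(\phi_{y'},M(E)B(E)\phi_y)\dd E+O(\log t)$. By Plancherel's theorem, the identity $\int_{\mathbb R}\ep{\iu rh}\Xi\ep{-\iu rh}\dd r=\Omega_+\xi\Omega_+^*-\Omega_-\xi\Omega_-^*$ reads
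\[
2\pi\sum_{y,y'}\Xi_{yy'}|\phi_y(E)\rangle\langle\phi_{y'}(E)|=S(E)^*\xi(E)S(E)-\xi(E)\,.
\]
So the derivative is $t\int\frac{\dd E}{2\pi}\tr((S^*\xi S-\xi)MB)(E)+O(\log t)$. This is the derivative of the right side of (\ref{free}). Integration over $s$ ends the proof.\teop

\subsection{Parts (i, ii)}\label{p12}

{\bf Weights.} We cut $[0,t]$ at the integers. Then $U_t$ is a product of $\ell$ factors, with later times to the left. The factor number $x=0,\dots,\ell-1$ arises from $U_1$ by $a^\#(\delta_y)\mapsto a^\#(\ep{\iu xh}\delta_y)$, except that the last one arises from $U_{t-\ell+1}$. The inverse factors make up $U_t^{-1}$, in the opposite order.

As labels we take $k=(\nu,y)$, where $\nu=+$ refers to $U_t$ and $\nu=-$ to $U_t^{-1}$. Let $r_k$ be a suitable multiple of $\ep{-|y|}$, and let $\rho_y=\ep{-2|y|}$. Expand each factor in normal ordered monomials, and substitute
\[
a^*(\ep{\iu xh}\delta_y)\mapsto\rho_y^{-1}\bar\psi_{xk}\,,\qquad a(\ep{\iu xh}\delta_y)\mapsto\rho_y^{-1}\psi_{xk}\,.
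\]
Let $w_x$ be the product of the two series with time $x$. Apart from the last one, these weights are copies of a single weight $w$. They do not depend on $N$ or $\xi$. We claim that for every $R$ there is a constant $b_R$ with
\begin{equation}\label{wb}
\|w_x-1\|_R\le\ep{b_R|u|}-1\,.
\end{equation}

We may take $R\ge1$. A field at $y$ then contributes the factor $\omega_y=R^{1/2}/(\rho_yr_k)\ge1$ to the norm. In a product of fields, those at one site combine to one of $0,1,a,a^*,a^*a$ or $1-a^*a$. After normal ordering, the product therefore has norm at most $\prod(2\omega_y)$, taken over its fields. Since $h$ has finite range and bounded entries, $\sum_{y'}|(\delta_{y'},\ep{\iu sh}\delta_y)|\,\omega_{y'}$ is bounded for $|s|\le1$, for each of the finitely many $y$ occurring in $W$. The $p$-th term of the Dyson series of $U_s^{\pm1}$, $(s\le1)$, thus has norm at most $(b_R|u|/2)^p/p!$. This gives (\ref{wb}).

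{\bf Covariance.} Let $\xi$ be as in Lemma~\ref{one}. By (\ref{factor}, \ref{contr}) and Wick's rule,
\begin{gather}
\chi_t[\xi]=\det(D\ep{-\xi})\,Z(C)\,,\label{rep}\\
C^{kk'}_{xx'}=\rho_y\rho_{y'}\bigl(\ep{\iu xh}\delta_y,(\mathcal M_{\nu\nu'}-\theta)\,\ep{\iu x'h}\delta_{y'}\bigr)\,.\nonumber
\end{gather}
Here $\theta=1$ if $\nu=\nu'$ and $\nu(x-x')>0$, and $\theta=0$ otherwise. It accounts for an annihilator standing to the left of a creator within $U_t$ or within $U_t^{-1}$. Eq.~(\ref{rep}) was derived for finite leads. At fixed $t$ it survives the limit: $h$, $\xi$, $N$ and $D^{-1}$ converge strongly, (\ref{Btr}) converges in trace norm, and the proof of (\ref{wb}) provides a common majorant for the series defining $Z$.

For a bounded function $g$ on $[-\pi,\pi]$, possibly with values in the operators on the label space, let $T(g)$ be the operator with entries $\int\ep{-\iu(x-x')E}g(E)\frac{\dd E}{2\pi}$, $(x,x'\in\mathbb Z)$. Let $T_\ell(g)$ be its compression to $\ell$ consecutive times. We compare $C$ with $T_\ell(c)$, where
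\begin{equation}\label{c}
c^{kk'}(E)=\rho_y\rho_{y'}\Bigl(2\pi\bigl(\phi_y(E),\mathcal M_{\nu\nu'}(E)\phi_{y'}(E)\bigr)-\delta_{\nu\nu'}\vartheta^\nu_{yy'}(E)\Bigr)\,.
\end{equation}
Here $\vartheta^\pm_{yy'}$ is the part of the Fourier series of $2\pi(\phi_y(E),\phi_{y'}(E))$ with strictly positive, resp.\ negative, frequencies. It reproduces the term $\theta$ exactly. Since this projection is bounded on H\"older spaces (Privalov's theorem), $\vartheta^\pm_{yy'}$ is continuous and polynomially bounded in $|y|,|y'|$. We obtain
\begin{gather}
\|C\|+\sup_E\|c(E)\|=O(1)\,,\qquad\|C-T_\ell(c)\|_1=O(\log t)\,,\label{e1}\\
\|T_{\ell+\ell'}(c)-T_\ell(c)\oplus T_{\ell'}(c)\|_1=O(\log(1+\ell))\,.\label{e2}
\end{gather}
For fixed $k,k'$, (\ref{e1}) follows from Lemma~\ref{one} and (\ref{e2}) from Lemma~\ref{hankel}. For the latter note that an off-diagonal block of $T(\vartheta^\pm_{yy'})$ either vanishes or equals that of $T(2\pi(\phi_y,\phi_{y'}))$. The constants are polynomial in $|y|,|y'|$, and the factors $\rho_y\rho_{y'}$ make them summable.

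{\bf Conclusion.} Take $\xi=\lambda(Q-1/2)$ with $\lambda\in\mathcal D$, so that $\|\Im\xi\|\le b/2<\pi/2$. By (\ref{e1}) there is an $R$, independent of $t$, $N$ and $\lambda$, with $\|C\|,\|c(E)\|\le R/4$. By (\ref{wb}) there is then a $u_0$ such that Prop.~\ref{LY} applies for $|u|<u_0$, with $\epsilon=O(u)$. Neither factor in (\ref{rep}) vanishes, which is (i).

Let $F_\ell=F(T_\ell(c))$, with all weights equal to $w$. By Prop.~\ref{LY}(a, b) and (\ref{e1}), $F(C)=F_\ell+O(\log t)$. By Prop.~\ref{LY}(b) and repeated use of (\ref{e2}), $F_{\ell\ell'}=\ell'F_\ell+O(\ell'\log(1+\ell))$. Interchanging $\ell$ and $\ell'$ shows that $F_\ell/\ell$ is a Cauchy sequence. Its limit $\mathcal P(c)$ satisfies
\begin{equation}\label{press}
F_\ell=\ell\,\mathcal P(c)+O(\log(1+\ell))\,,\qquad|\mathcal P(c)|\le2\epsilon\,.
\end{equation}
With (\ref{free}) this proves (\ref{main}) for $f=f_0+\mathcal P(c)$, which is analytic as a uniform limit of analytic functions. Finally, $c(E)$ and the integrand of $f_0$ are Lipschitz functions of $N(E)$, and $\|T_\ell(g)\|_1\le\ell\int|g|\frac{\dd E}{2\pi}$ for scalar $g$. So Prop.~\ref{LY}(b) gives the last claim of (ii).\teop

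\subsection{Part (iii)}

{\bf The self-energy.} We return to Prop.~\ref{LY}, with all weights equal to $w$. For $\|C\|\le R/2$ define $\Sigma(C)=F'(C)(1-CF'(C))^{-1}$. Then
\begin{equation}\label{dyson}
F'=\Sigma(1+C\Sigma)^{-1}\,,\qquad\|\Sigma\|\le\frac1{2R}\,.
\end{equation}
We shall show that $\Sigma$ is almost local and insensitive to long range changes of $C$. This rests on a variant of a bound from \cite{MS}.

\begin{lma}\label{graph}
Consider a finite connected graph without bridges, loops and multiple edges being allowed, and two of its vertices $a,b$, possibly equal. Give each edge $e$ an orientation and a matrix $A_e$ on $\ell^2(\mathbb Z)$ with finitely many non-zero entries. Let $\mathsf m(x,x')$ be the sum of $\prod_eA_e(x_{e_-},x_{e_+})$ over all assignments of integers to the vertices with $x_a=x$, $x_b=x'$. Then
\[
\sum_{x'}|\mathsf m(x,x')|\le\prod_e\|A_e\|\,.
\]
The map $(A_e)\mapsto\mathsf m(x,\cdot)\in\ell^1(\mathbb Z)$ extends to bounded operators, and is continuous on bounded sets for $*$-strong convergence.
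\end{lma}

\paragraph{Proof.} We write $\sum_{x'}\mathsf m(x,x')$ as $(e_x,L_q\cdots L_1e_x)$, with operators $L_i$ between tensor powers of $\ell^2(\mathbb Z)$. Each $L_i$ is one of the following, tensored with identities: an $A_e$ or its transpose; the isometry $e_z\mapsto e_z\otimes e_z$, which copies a factor; or its adjoint, which merges two factors. Each edge is used once, and the variable of each vertex is carried by some tensor factor at some stage.

Such a product is built by induction. A connected graph without bridges is obtained from the single vertex $a$ by successively attaching paths whose endpoints, possibly equal, are already present. For the single vertex take the empty product. To attach a path, start from the endpoint that is carried at the earlier stage. Copy its factor there, and apply the matrices of the path to the copy. Keep that factor unchanged until the stage carrying the other endpoint, and merge the two.

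Cutting the product at a stage where $b$ is carried gives $\mathsf m(x,x')=(\Phi',1_{x'}\Phi)$. Here $1_{x'}$ projects one factor onto $e_{x'}$, $\Phi=L_i\cdots L_1e_x$ and $\Phi'=L_{i+1}^*\cdots L_q^*e_x$. These vectors are defined for all bounded $A_e$ and depend continuously on them in the stated sense. Both claims now follow from $\sum_{x'}|(\Phi',1_{x'}\Phi)|\le\|\Phi\|\|\Phi'\|$.\teop\newline

For $0\le s\le1$ let $T^s(g)$ be the matrix $T_{2\ell}(g)$ on the times $[-\ell,\ell)$, with its entries between $[-\ell,0)$ and $[0,\ell)$ multiplied by $s$. Let $\Pi_d$ project onto the times in $[-\ell,\ell)$ at distance more than $d$ from $-\ell$, $0$ and $\ell$. Operators on an interval of times are extended by zero.

\begin{lma}\label{self}
To each symbol $c$ with $\sup\|c(E)\|\le R/4$ belongs a norm continuous symbol $\sigma_c$, bounded by $1/(2R)$, such that
\begin{equation}\label{sloc}
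\lim_{d\to\infty}\ \sup_{\ell,s}\ \bigl\|\bigl(\Sigma(T^s(c))-T(\sigma_c)\bigr)\Pi_d\bigr\|=0\,.
\end{equation}
If such symbols $c_i$ converge to $c$ in norm almost everywhere, then $\sigma_{c_i}\to\sigma_c$ uniformly.
\end{lma}

\paragraph{Proof.} Let $\Sigma_p(C)$ be the part of $\Sigma(C)$ homogeneous of degree $p$ in $C$. For $\|C\|\le R/4$, (\ref{dyson}) and Cauchy's estimate give $\|\Sigma_p(C)\|\le2^{-p}/(2R)$, for any number of times. It therefore suffices to treat each $\Sigma_p$.

We use the Feynman expansion \cite{Sal}, with vertices given by the monomials of $\log w$. They have even degree and summable coefficients. The operator $F'$ is the sum of the connected graphs with two amputated external legs. Since all degrees are even, every bridge separates these two legs. Each graph is thus a chain of graphs without bridges, and (\ref{dyson}) is the Dyson equation: $\Sigma_p$ is the sum of the graphs with $p$ edges and no bridge. There are finitely many of them. After summing over labels, the kernel of $\Sigma_p(C)$ is an absolutely summable combination of kernels $\mathsf m$ from Lemma~\ref{graph}, times matrix units in the label space. The edge matrices are the blocks $C^{kk'}$.

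Hence $\Sigma_p$ extends to bounded operators on all times. Its row and column sums $\sum\|\Sigma_p(C)_{xx'}\|$ are uniformly bounded, and each column depends continuously on $C$, in the sense of that lemma. Define $\sigma_{c,p}$ by $T(\sigma_{c,p})=\Sigma_p(T(c))$. It has an absolutely convergent Fourier series and inherits the norm bound from finite intervals. We put $\sigma_c=\sum_p\sigma_{c,p}$. The last claim follows, since $T(c_i)\to T(c)$ $*$-strongly.

Seen from a time in $[-\ell,\ell)$ whose distance from $-\ell,0,\ell$ tends to infinity, $T^s(c)$ converges $*$-strongly to $T(c)$. So the column sums of $(\Sigma_p(T^s(c))-T(\sigma_{c,p}))\Pi_d$ tend to zero uniformly as $d\to\infty$, while its row sums stay bounded. The Schur test gives (\ref{sloc}).\teop\newline

{\bf Reduction to small $\lambda$ and $u$.} By (ii), the functions $(\log\chi_t-tf)/\log t$ and the difference quotients of $f$ with respect to $\mu_j$ are bounded analytic families on $\mathcal D\times\{|u|<u_0\}$. By Vitali's theorem it suffices to prove (\ref{log}, \ref{css}) for $(\lambda,u)$ near $(0,0)$.

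There we may treat the counting field as part of the interaction. In (\ref{chi}) we have $\Gamma(\ep{\lambda Q})\ep{-\iu tH}\Gamma(\ep{-\lambda Q})=\ep{-\iu tH_\lambda}$, where $H_\lambda-\dd\Gamma(h)$ is a number conserving polynomial on finitely many sites, with coefficients $O(|\lambda|+|u|)$. We repeat the construction of Subsection~\ref{p12}, with this polynomial in place of $uW$ for $\nu=+$. The result is $\chi_t(\lambda)=Z(C)$ and $f=\mathcal P(c)$, where now $C$ and $c$ are taken at $\xi=0$ and $\|w_x-1\|_R=O(|\lambda|+|u|)$.

At $\xi=0$ we have $B=1$ and $M=N$. The second estimate in (\ref{wave}) improves (\ref{e1}) to $\|C-T_\ell(c)\|_1=o(\log t)$. Therefore
\begin{equation}\label{red}
\log\chi_t(\lambda)=F_\ell+o(\log t)\,.
\end{equation}
By (\ref{c}), the symbol is a continuous function independent of the $\mu_j$, plus
\[
\sum_jN_j(E)\Delta_j(E)\,,\qquad\Delta_j^{kk'}(E)=2\pi\rho_y\rho_{y'}\,\overline{\phi_{y,j}(E)}\,\phi_{y',j}(E)\,.
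\]
Each $\Delta_j(E)$ has rank at most one. For a Fermi energy $\mu$ we put
\[
c_\mu=c(\mu+0)\,,\qquad\Delta_\mu=\sum_{j:\,\mu_j=\mu}\Delta_j(\mu)\,,\qquad A_\mu=\bigl(1+\sigma(\mu)c_\mu\bigr)^{-1}\sigma(\mu)\Delta_\mu\,,
\]
where $\sigma=\sigma_c$. Then $c(\mu-0)=c_\mu+\Delta_\mu$, and $A_\mu$ has finite rank and norm less than $1/2$.

{\bf The logarithm.} We compute the effect of cutting an interval in two:
\begin{equation}\label{cut}
F_{2\ell}-2F_\ell=\int_0^1\tr\bigl(F'(T^s(c))K\bigr)\,\dd s\,,\qquad K=T^1(c)-T^0(c)\,.
\end{equation}
Write $X\sim Y$ if $\|X-Y\|_1=o(\log\ell)$, uniformly in $s$. Let $g_\mu$ be the indicator function of $E<\mu$, times a smooth function with values in $[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Let $K_\mu=T^1(g_\mu)-T^0(g_\mu)$. Subtracting $\sum_\mu\Delta_\mu g_\mu$ removes the jumps of $c$. The second claim of Lemma~\ref{hankel}, summed over labels as in (\ref{e2}), gives
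\begin{equation}\label{K}
K\sim\sum_\mu\Delta_\mu\otimes K_\mu\,.
\end{equation}

Let $\mathsf S=T(\ep{\iu E})$ be the shift. We say that a scalar matrix $X$ on $[-\ell,\ell)$ is {\em concentrated at $\mu$} if
\[
\|X\|=O(1)\,,\qquad\|X\|_1=O(\log\ell)\,,\qquad\|(\mathsf S-\ep{\iu\mu})X\|_1=O(1)\,.
\]
This is true of $K_\mu$. Indeed, its non-zero entries are $\iu\ep{-\iu\mu(x-x')}/(2\pi(x-x'))$ up to rapidly decaying terms. Apart from boundedly many rows, the entries of $(\mathsf S-\ep{\iu\mu})K_\mu$ are thus $O((|x|+|x'|)^{-2})$, and the norms of its columns are summable. The property is preserved under left multiplication by $T^s(g_\mu)$ and by projections onto intervals, since these commute with $\mathsf S$ up to bounded rank.

Let $X$ be concentrated at $\mu$, let $\Delta$ be a fixed finite rank operator on the label space, and let $g$ be a bounded symbol, norm continuous at $\mu$. Up to an arbitrarily small uniform error, $g-g(\mu)$ is a bounded function times $\ep{\iu E}-\ep{\iu\mu}$. Hence $T(g)(\Delta\otimes X)\sim g(\mu)\Delta\otimes X$. Applying this to the two halves of the interval gives the same relation for $T^s(g)$. We use it for $g=c-\Delta_\mu g_\mu$ and for $g=\sigma$, and find
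\begin{align*}
T^s(c)(\Delta\otimes X)&\sim\bigl(c_\mu+\Delta_\mu\otimes T^s(g_\mu)\bigr)(\Delta\otimes X)\,,\\
\Sigma(T^s(c))(\Delta\otimes X)&\sim\sigma(\mu)\Delta\otimes X\,.
\end{align*}
The second line also uses (\ref{sloc}) and $\|(1-\Pi_d)X\|_1=O(d)$. The right sides are again sums of terms of the form $\Delta\otimes X$.

We may therefore make these replacements in each term of the Neumann series of (\ref{dyson}). That series converges geometrically in norm, and $\|K_\mu\|_1=O(\log\ell)$, so we may make them in its sum:
\[
F'(T^s(c))(\Delta_\mu\otimes K_\mu)\sim\bigl(1+A_\mu\otimes T^s(g_\mu)\bigr)^{-1}(A_\mu\otimes K_\mu)\,.
\]
The trace of the right side is $\partial_s\log\det(1+A_\mu\otimes T^s(g_\mu))$. By (\ref{cut}, \ref{K}),
\[
F_{2\ell}-2F_\ell=\sum_\mu\sum_{a}\bigl(\log\det T_{2\ell}(1+ag_\mu)-2\log\det T_\ell(1+ag_\mu)\bigr)+o(\log\ell)\,,
\]
where $a$ runs over the non-zero eigenvalues of $A_\mu$, with multiplicity. The scalar symbol $1+ag_\mu$ takes values in the right half plane and is smooth except for one jump, of ratio $1+a$. For such a symbol the Fisher-Hartwig theorem \cite{Ba} states that
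\[
\log\det T_\ell(1+ag_\mu)=\ell\int\frac{\dd E}{2\pi}\log(1+ag_\mu)+\Bigl(\frac{\log(1+a)}{2\pi}\Bigr)^2\log\ell+O(1)\,.
\]
Thus $F_{2\ell}-2F_\ell=-\gamma\log\ell+o(\log\ell)$, with
\begin{equation}\label{gam}
\gamma=\sum_\mu\sum_a\Bigl(\frac{\log(1+a)}{2\pi}\Bigr)^2\,.
\end{equation}
By telescoping,
\[
F_\ell-\ell f=-\sum_{i\ge0}2^{-i-1}\bigl(F_{2^{i+1}\ell}-2F_{2^i\ell}\bigr)=\gamma\log\ell+o(\log\ell)\,.
\]
Together with (\ref{red}) this is (\ref{log}).

{\bf The coefficient.} Raise $\mu_j=\mu$ by $\eta>0$. The symbol changes by $\dot c=1_{(\mu,\mu+\eta)}\Delta_j$. Let $c_s=c+s\dot c$ and $\sigma_s=\sigma_{c_s}$. By (\ref{dyson}, \ref{sloc}), $F'(T_{2\ell}(c_s))$ converges strongly to $T(\sigma_s(1+c_s\sigma_s)^{-1})$ when seen from times far from $-\ell,0,\ell$. Integrating $\partial_sF(T_{2\ell}(c_s))/2\ell$ over $s$ and letting $\ell\to\infty$, we get
\[
\mathcal P(c+\dot c)-\mathcal P(c)=\int_0^1\dd s\int_\mu^{\mu+\eta}\frac{\dd E}{2\pi}\,\tr\bigl((1+\sigma_sc_s)^{-1}\sigma_s\Delta_j\bigr)(E)\,.
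\]
As $\eta\to0$, $\sigma_s\to\sigma$ uniformly in $s$ and $E$, by Lemma~\ref{self}. If the Fermi energies are distinct, then $\Delta_\mu=\Delta_j(\mu)$, and $A_\mu$ has rank at most one. With $a_j=\tr A_\mu$ we find
\[
\frac{\partial f}{\partial\mu_j}=\frac1{2\pi}\int_0^1\tr\bigl((1+sA_\mu)^{-1}A_\mu\bigr)\,\dd s=\frac{\log(1+a_j)}{2\pi}\,.
\]
Lowering $\mu_j$ gives the same integral with $1-s$ in place of $s$. So (\ref{gam}) is (\ref{css}).

If there are conserved species, then $w$ and $c$ are invariant under a separate phase rotation of each. Hence $c$, $\sigma$ and $A_\mu$ are block diagonal. Each block of $A_\mu$ has rank at most one, and the last computation applies within it.\teop

\subsection{Part (iv)}

For $\xi=\lambda Q$ the symbol $c$ is unbounded as $\lambda\to\pm\infty$. We cure this by also counting the energy of the leads, whose total change $\varepsilon$ stays of order one. Let
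\[
\xi_+=Q+(\mu_R-h_0)/V\,,\qquad\xi_-=Q+(h_0-\mu_L)/V\,.
\]
Choose $\eta>0$ with $\eta\|\xi_\pm\|\le1$, and let $\mathcal D_\pm=\{\pm\Re\lambda>-\eta,\ |\Im\lambda|<\eta\}$. Lemma~\ref{one} and (\ref{rep}--\ref{e2}) apply to $\xi=\lambda\xi_\pm$, locally uniformly in $\lambda\in\mathcal D_\pm$. The integral in (\ref{free}) is still $f_0(\lambda)$, since $\xi(E)-\lambda Q$ is a scalar.

{\bf The symbol is bounded on all of $\mathcal D_\pm$.} It suffices to consider $\pm\Re\lambda\ge0$. The two values that $\Re\xi(E)$ takes on the left and right leads are then, in one order or the other,
\[
p=|\Re\lambda|\,(\mu_L-E)/V\,,\qquad q=|\Re\lambda|\,(\mu_R-E)/V\,.
\]
We drop the argument $E$. Since $N$ is a projection, (\ref{BDM}) gives
\[
M=N(NBN)^{-1}N\,,\qquad B-BMB=N'(N'B^{-1}N')^{-1}N'\,,
\]
with the inverses taken on the ranges of $N$ and $N'$.

For $E<\mu_R$ we have $N=1$ and $p,q\ge0$. The entries of $\mathcal M$ are $1,B^{-1},0,1$, all of norm at most $1$. For $E>\mu_L$ we have $N=0$ and $p,q\le0$. The only non-zero entry is $-B$, again of norm at most $1$.

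In between, $N=1-Q$ and $p\ge0\ge q$. By hypothesis and continuity there is a $\tau>0$ with $\tau\le\tau_i(E)\le1-\tau$. Since $S$ is unitary, all four of its blocks have singular values at least $\sqrt\tau$. Using $\Re\ep{\pm\xi}\ge\cos(1)\,\ep{\pm\Re\xi}$ we get
\[
\Re NBN\ge\cos(1)\,\tau\ep{p}N\,,\qquad\Re N'B^{-1}N'\ge\cos(1)\,\tau\ep{-q}N'\,.
\]
As $\|B\|\le\ep p$, all entries of $\mathcal M$ have norm at most $1/(\tau\cos1)$.

There is hence a single $R$ with $\|c(E)\|\le R/4$ on $\mathcal D_\pm$. We take it so large that also $\|C\|\le R/4$ near $\lambda=0$. Choose $u_1$ so that Prop.~\ref{LY} applies with this $R$ for $|u|<u_1$. By (\ref{press}), $f_\pm=f_0+\mathcal P(c)$ is analytic on $\mathcal D_\pm$, and $|f_\pm-f_0|\le2\epsilon=O(u)$ there. Near $\lambda=0$ it is the limit of $t^{-1}\log\chi_t[\lambda\xi_\pm]$, as in Subsection~\ref{p12}. For real $u$ it is thus real on the real axis, and $f_\pm(0)=0$.

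{\bf The limit.} For large $\lambda$ we have not bounded the finite time covariance $C$ by $R$. But it differs from $T_\ell(c)$ by $O(\log t)$ in trace norm. By Prop.~\ref{LY}(a, c) and (\ref{free}, \ref{press}), the analytic functions
\[
\varphi_t(\lambda)=\chi_t[\lambda\xi_\pm]\,\ep{-tf_\pm(\lambda)}
\]
satisfy $|\varphi_t|\le t^{O(1)}$, locally uniformly on $\mathcal D_\pm$. Also $\varphi_t(0)=1$.

Let $\mathcal I\subset\mathcal D_\pm$ be a compact real interval of positive length. Let $\mathcal R$ be a rectangle with closure in $\mathcal D_\pm$ that contains $\mathcal I$ and $0$ in its interior. By the two-constants theorem, $1\le(\sup_{\mathcal I}|\varphi_t|)^\theta(\sup_{\mathcal R}|\varphi_t|)^{1-\theta}$, with $\theta>0$ independent of $t$. Therefore
\[
\sup_{\lambda\in\mathcal I}\bigl(t^{-1}\log\chi_t[\lambda\xi_\pm]-f_\pm(\lambda)\bigr)\longrightarrow0\,.
\]
For real $\lambda$, the functions $t^{-1}\log\chi_t[\lambda\xi_\pm]$ are convex, vanish at $0$ and are locally uniformly bounded above. So they are locally equicontinuous. As $\mathcal I$ is arbitrary, they converge to $f_\pm$ at every real point of $\mathcal D_\pm$.

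{\bf Removing the energy.} For finite leads, $\chi_t[\lambda Q+\alpha h_0]$ is the expectation of $\ep{\lambda n+\alpha\varepsilon}$. Let $H_0=\dd\Gamma(h_0)$. For real $\alpha$,
\begin{align*}
\chi_t[\alpha h_0]&\le\|\ep{\alpha H_0/2}\ep{-\iu tH}\ep{-\alpha H_0/2}\|^2
\le\|\ep{\alpha H_0/2}\ep{-\alpha H/2}\|^2\,\|\ep{\alpha H/2}\ep{-\alpha H_0/2}\|^2\\
&\le\exp\Bigl(2|\alpha|\sup_{|s|\le|\alpha|/2}\|\ep{sH_0}(H-H_0)\ep{-sH_0}\|\Bigr)\,.
\end{align*}
This bound is uniform in $t$ and in the length of the leads, because $H-H_0$ is a fixed polynomial and $\|h_0\|\le1$. Now $\chi_t[\lambda\xi_\pm]$ is the expectation of $\ep{\lambda(n\mp\varepsilon/V)}$. For real $\lambda$ and $r>1$, H\"older's inequality gives
\[
\mathrm{const}\cdot\chi_t[\lambda\xi_\pm/r]^{\,r}\le\chi_t(\lambda)\le\mathrm{const}\cdot\chi_t[r\lambda\xi_\pm]^{1/r}\,,
\]
with positive constants independent of $t$. Letting $t\to\infty$ and then $r\downarrow1$, we obtain $t^{-1}\log\chi_t(\lambda)\to f_\pm(\lambda)$ on $\mathcal D_\pm\cap\mathbb R$. These two overlapping half-lines cover $\mathbb R$.\teop

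\section{Examples}\label{exa}

Both examples are built on one level of energy $E_0$, at a site $0$. It is joined to the first sites of a left and a right lead by hopping amplitudes $g_L,g_R>0$. With $g^2=g_L^2+g_R^2$ and $z=(\zeta+\zeta^{-1})/2$,
\[
G_{00}(z)=\frac{-2\zeta}{1-2E_0\zeta+(1-4g^2)\zeta^2}\,.
\]
The other entries of $G$ are polynomials in $\zeta$ and $G_{00}$. The denominator has no zero in the closed unit disc if $|E_0|<1-2g^2$, which we assume. Then (\ref{A}) holds. The transmission probability is
\[
\tau(E)=\frac{16g_L^2g_R^2\,(1-E^2)}{(E_0-(1-2g^2)E)^2+4g^4(1-E^2)}\,.
\]
It is positive inside the band. It is less than $1$ if $g_L\ne g_R$, or if $E\ne E_0/(1-2g^2)$.

\subsection{Example 1}

The Anderson model consists of two copies of this system, one for each spin, with $W=a^*_{0\uparrow}a_{0\uparrow}a^*_{0\downarrow}a_{0\downarrow}$. Let $Q$ project onto the two right leads. Parts (i, ii) hold at all temperatures, so that the expansion of its counting statistics in $u$, studied in \cite{GK}, converges for these leads.

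At zero temperature, let $-1<\mu_R<\mu_L<1$. The two spins are conserved species, and part (iii) gives
\[
\gamma=2\Bigl(\frac{\partial f}{\partial\mu_{L\uparrow}}\Bigr)^2+2\Bigl(\frac{\partial f}{\partial\mu_{R\uparrow}}\Bigr)^2\,.
\]
If the contacts are unequal, or the resonance lies outside $[\mu_R,\mu_L]$, part (iv) applies as well. The currents having a finite large deviation rate then fill the interval $[0,V/\pi]$, exactly as without interaction.

\subsection{Example 2}

The interacting resonant level model has one copy, with
\[
W=\bigl(a_0^*a_0-\tfrac12\bigr)\bigl(a_{L1}^*a_{L1}+a_{R1}^*a_{R1}-1\bigr)\,.
\]
Take $E_0=0$, $g_L=g_R<1/2$ and zero temperature. The map $a_y\mapsto(-1)^{|y|}a_y^*$, followed by the exchange of the leads, preserves $H$. It sends $(\mu_L,\mu_R)$ to $(-\mu_R,-\mu_L)$, and changes the transferred charge by at most one. Hence it preserves $f$. At $\mu_L=-\mu_R=V/2$, with $0<V<2$, it follows that $\partial f/\partial\mu_L=-\partial f/\partial\mu_R=\dd f/\dd V$. Part (iii) becomes
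\[
\log\chi_t(\lambda)=tf(\lambda)+2\Bigl(\frac{\dd f(\lambda)}{\dd V}\Bigr)^2\log t+o(\log t)\,.
\]
This is the relation proposed in \cite{CSS}, here for small $u$. Part (iv) does not cover this symmetric case, since $\tau(0)=1$. It does apply as soon as $g_L\ne g_R$.

\end{document}
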